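# Convergence of Dziuk's scheme for mean curvature flow of closed surfaces with linear and quadratic finite elements

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dziuk's 1990 scheme for mean curvature flow uses piecewise linear finite elements. For closed surfaces, its convergence has been proved only for elements of degree $k\ge3$. We prove convergence of the unmodified scheme for every $k\ge1$, on unstructured quasi-uniform meshes and on any time interval on which the flow is smooth. The $L^2$ distance to the exact surface is $O(\tau+h^{k+1})$. For $k\ge2$, no relation between the step size $\tau$ and the mesh size $h$ is needed. For $k=1$, we need only a lower bound $\tau\ge C_*h^2$.

## 1. The problem and the result

Let $\Gamma(t)\subset\mathbb R^3$, $0\le t\le T$, be a smooth mean curvature flow of closed, connected, embedded surfaces. Its flow map $X(t):\Gamma(0)\to\Gamma(t)$ satisfies $\partial_tX=(\Delta_{\Gamma(t)}\mathrm{id})\circ X$. Let $d(\cdot,t)$ be the signed distance to $\Gamma(t)$.

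Let $M$ be a polyhedral surface with vertices on $\Gamma(0)$, taken from a shape-regular, quasi-uniform family of triangulations of size $h$. As usual, the closest-point map $\pi:M\to\Gamma(0)$ is assumed to be a bi-Lipschitz bijection, uniformly in $h$. Let $S$ be the space of continuous piecewise polynomials of degree $k$ on $M$, and let $I$ be Lagrange interpolation.

Put $t_n=n\tau$ and $x^0=I\pi$. Given $x^n\in S^3$, regard functions on $M$ as functions on $\Gamma_h^n=x^n(M)$. Dziuk's scheme [1] determines $x^{n+1}\in S^3$ by
$$
\int_{\Gamma_h^n}\frac{x^{n+1}-x^n}{\tau}\cdot\phi+\int_{\Gamma_h^n}\nabla_{\Gamma_h^n}x^{n+1}:\nabla_{\Gamma_h^n}\phi=0\qquad(\phi\in S^3).\tag{1}
$$

### Previous results

For closed surfaces, B. Li [2] proved convergence of the time-continuous version of (1) for $k\ge6$. Bai and Li [3] proved convergence of (1) for $k\ge3$, with $\tau$ bounded above by a power of $h$. To my knowledge this is the best previous result, and the cases $k=1,2$ were open.

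For curves, linear elements were treated by Dziuk [4] and by Ye and Cui [5]. Bai [6] recently obtained the optimal $L^2$ rate for a stabilized linear scheme for curves with $\tau\simeq h^2$.

Other methods are known to converge for closed surfaces:

- The method of Kovács, Li and Lubich [7], which also evolves the normal and the curvature. Li and Tang [8] obtained optimal $L^2$ bounds for this approach, including linear elements.
- The DeTurck scheme of Deckelnick and Styles [9].
- The Barrett–Garcke–Nürnberg method with $k\ge6$ and $\tau\simeq h^2$, by Y. Li [10].

### Main theorem

**Theorem 1.** Let $k\ge1$. There are $c_0,C>0$, depending only on $k$, the flow on $[0,T]$ and the constants of the mesh family, with the following property. Suppose that $h,\tau\le c_0$ and, **only if $k=1$**, that $h^2\le c_0\tau$. Then (1) is well defined for $t_n\le T$, the maps $x^n$ are uniformly bi-Lipschitz embeddings, and
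$$
\|d(\cdot,t_n)\|_{L^2(\Gamma_h^n)}\le C(\tau+h^{k+1}),\tag{2}
$$
$$
\|\nu_h^n-\nabla d(\cdot,t_n)\|_{L^2(\Gamma_h^n)}\le C(\tau+h^{k}),\tag{3}
$$
$$
\|x^n-X(t_n)\circ\pi\|_{L^\infty(M)}\le C(\tau+h^{k}).\tag{4}
$$
Here $\nu_h^n$ is the unit normal of $\Gamma_h^n$. For $k\ge2$, the time-continuous scheme has a solution on $[0,T]$, and it satisfies the same bounds with $\tau=0$.

Thus Dziuk's original linear scheme converges, and it attains the optimal order $h^2$ for $\tau=h^2/c_0$. The quadratic case is also new. For $k\ge3$, the theorem removes the step-size restriction. The orders in $h$ in (2) and (3) are those of interpolation. We make no claim for $k=1$ and $\tau<h^2/c_0$, a range that includes the time-continuous linear scheme.

### Method

Kovács [11], extending Dziuk and Elliott [12], analysed linear equations on surfaces with *prescribed* motion using two facts. Lifting along normals perturbs the bilinear forms only at order $h^{k+1}$. Moreover, a Ritz map has errors of this order even after material differentiation.

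We apply this idea to the *unknown height function* of the computed surface, on the mesh that the scheme itself generates. This mesh drifts tangentially with a rough velocity. The two main new estimates are a localized bound for the drift (Section 5) and a bound for the discrete material derivative of the Ritz map under such a drift (Section 7).

Projecting onto a smooth surface at every step is an idea of [3]. Comparison with a time-discrete solution follows Li and Sun [13]. A lower bound on $\tau$ provides tangential stability for other schemes in [6, 10].

**Notation.** The norms of $L^2$, $L^\infty$ and $W^{1,\infty}$ are $\|\cdot\|$, $\|\cdot\|_\infty$ and $\|\cdot\|_{1,\infty}$. Pointwise, $|f|_1=|f|+|\nabla f|$ and $|f|_2=|f|_1+|\nabla^2f|$. We put $\Lambda=1-\Delta$. A coefficient is called *smooth* if the finitely many derivatives of it that we use are bounded independently of $n,h,\tau$.

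## 2. The time-discrete flow

Let $p'$ and $d'$ be the closest-point map and the signed distance of a smooth surface with normal $\nu'$ at a point $q$. For a small vector $E$, write $z=\nu'\cdot E$ and $\eta=P'E$, where $P'=\mathrm{Id}-\nu'\nu'^{\mathsf T}$. Taylor expansion at $q+z\nu'$ gives
$$
p'(q+E)=q+\eta+\Phi_1[E,\eta],\qquad d'(q+E)=z+\Phi_2[\eta,\eta],\tag{5}
$$
with bilinear maps $\Phi_i$ that depend smoothly on $(q,E)$.

Define $\Gamma^0=\Gamma(0)$ and
$$
u^n=(1-\tau\Delta_{\Gamma^n})^{-1}\mathrm{id}=\mathrm{id}+\tau v^n,\qquad\Gamma^{n+1}=u^n(\Gamma^n).
$$

**Proposition 2.** Fix $j$. For small $\tau$ and $t_n\le T$, the surface $\Gamma^n$ is a normal graph over $\Gamma(t_n)$ whose height satisfies $\|\varrho^n\|_{C^j}\le C\tau$. The maps $u^n$ between these surfaces are diffeomorphisms, and $\|v^n-\Delta_{\Gamma^n}\mathrm{id}\|_{C^j}\le C\tau$.

*Proof.* Fix a large even $s$. On $\Gamma(t_n)$ use the Sobolev norms $\|f\|_{(i)}=\|\Lambda^{i/2}f\|$. If $(1+\tau\Lambda)g=g_0+\tau(f_1+f_2)$, then
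$$
\|g\|_{(s)}^2\le\|g_0\|_{(s)}^2+2\tau\|f_1\|_{(s-1)}^2+2\|f_2\|_{(s-2)}^2.\tag{6}
$$
Indeed, on the $\lambda$-eigenspace of $\Lambda$, the function $g$ is a convex combination of $g_0$ and $(f_1+f_2)/\lambda$, and the second weight is at most $\min(1,\tau\lambda)$.

Suppose that $e_n:=\|\varrho^n\|_{(s)}\le\sqrt\tau$, and write $\varrho=\varrho^n$. The graph has metric $(\mathrm{Id}+\varrho\nabla\nu)^2+\nabla\varrho\otimes\nabla\varrho$. Its Laplacian therefore satisfies
$$
(\Delta_\varrho-\Delta)f=\alpha_1*\nabla^2f+(\alpha_2+\alpha_3*\nabla^2\varrho)*\nabla f.
$$
Here $*$ denotes a contraction, and the $\alpha_i$ are smooth functions of position and $(\varrho,\nabla\varrho)$ that vanish when $(\varrho,\nabla\varrho)=0$.

Let $\mathsf X=X(t_{n+1})\circ X(t_n)^{-1}$, $U=u^n\circ(\mathrm{id}+\varrho\nu)$ and $E=U-\mathsf X$. Since $(1-\tau\Delta)\mathsf X=\mathrm{id}+O(\tau^2)$,
$$
(1+\tau\Lambda)E=\varrho\nu+\tau\big[E+(\Delta_\varrho-\Delta)(\mathsf X+E)+O(\tau)\big].\tag{7}
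$$
Split the bracket as $f_1+f_2$, with $f_2=\alpha_3*\nabla^2\varrho*\nabla\mathsf X+(\Delta_\varrho-\Delta)E$. Then
$$
\|f_1\|_{(s-1)}\le C(\tau+e_n+\|E\|_{(s)}),\qquad\|f_2\|_{(s-2)}\le C\sqrt\tau\,(e_n+\|E\|_{(s)}).
$$
Thus (6) gives $\|E\|_{(s)}\le C(e_n+\tau)$.

Let $\nu'=\nu+O(\tau)$ be the normal of $\Gamma(t_{n+1})$ at $\mathsf X$. Multiply (7) by $\nu'^{\mathsf T}$ and by $P'$. The commutators with $\Lambda$ have order one, so they can be included in $f_1$. By (6), $z=\nu'\cdot E$ and $\eta=P'E$ satisfy
$$
\|z\|_{(s)}^2\le e_n^2+C\tau(e_n+\tau)^2,\qquad\|\eta\|_{(s)}^2\le C\tau(e_n+\tau)^2\le C\tau^2.
$$
Apply (5) to $\Gamma(t_{n+1})$. It gives $\|p'(U)-\mathrm{id}\|_{(s)}\le C\tau$ and $\|d'(U)-z\|_{(s)}\le C\tau^2$. Hence $p'(U)$ is a diffeomorphism, and $U$ parametrizes the graph of $\varrho^{n+1}=d'(U)\circ p'(U)^{-1}$.

Pullback by $p'(U)$ changes the metric by $O(\tau)$ in $H^{s-1}$. It therefore changes $\Lambda:H^i\to H^{i-2}$ by $O(\tau)$ for $2\le i\le s$. Consequently
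$$
e_{n+1}^2\le(1+C\tau)\|d'(U)\|_{(s)}^2\le(1+C\tau)e_n^2+C\tau^3.
$$
Gronwall's inequality gives $e_n\le C\tau\le\sqrt\tau$, which closes the induction.

Finally, $v^n=(1-\tau\Delta_{\Gamma^n})^{-1}\Delta_{\Gamma^n}\mathrm{id}$ is bounded in $H^{s-2}$, and $v^n-\Delta_{\Gamma^n}\mathrm{id}=\tau\Delta_{\Gamma^n}v^n$. ∎

The surfaces $\Gamma^n$ thus have uniformly smooth geometry. Let $\nu^n,p^n,d^n$ be their normals, closest-point maps and signed distances, defined on tubes of a fixed width.

## 3. Finite element tools

Put
$$
y^n=p^n\circ x^n,\qquad\rho^n=d^n\circ x^n.
$$
Let $D^i$ denote elementwise derivatives on $M$. Set $\kappa_n=1$ if $k=1$, and $\kappa_n=1+\|D^kx^n\|_\infty$ if $k\ge2$.

We call level $n$ *regular* if:

- $x^n$ takes values in the tube around $\Gamma^n$;
- $y^n:M\to\Gamma^n$ is an $L$-bi-Lipschitz bijection;
- $\|D^ix^n\|_\infty\le L$ for $1\le i\le\max(1,k-1)$, and $\kappa_nh^{k-1}\le1$.

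The number $L$ is fixed in Section 6. Constants $C$ may depend on $L$, but not on $\kappa_n$.

Fix a regular level and drop the index $n$. Identify $M$ with $\Gamma=\Gamma^n$ through $y$, so that $x=\mathrm{id}+\rho\nu$. Norms and gradients are taken on $\Gamma$. The usual inverse inequalities for functions in $S$ and their gradients hold on each triangle $K$. Put
$$
m(f,g)=\int_\Gamma fg,\qquad a(f,g)=\int_\Gamma\nabla f\cdot\nabla g,\qquad a^*=a+m.
$$
We abbreviate the pointwise interpolation error by
$$
\langle g\rangle=h^{-1}|g-Ig|+|\nabla(g-Ig)|.
$$

**Lemma 3.** Let $\chi\in S$.

- **(I1)** For Lipschitz $g$, $\ \|\langle g\chi\rangle\|_{L^2(K)}\le C\|\nabla g\|_{L^\infty(K)}\|\chi\|_{L^2(K)}$.
- **(I2)** For smooth $f$ on the tube, $\langle f\circ x\rangle\le C\kappa h^k\le Ch$. This covers $b$ and $\rho b$ for every smooth $b$ on $\Gamma$.
- **(I3)** For smooth $b$ and $q\in\{2,\infty\}$, $\ \|\langle b\chi\rangle\|_{L^q(K)}\le Ch\|\chi\|_{W^{1,q}(K)}$.
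- **(I4)** $\|\langle\Psi\rangle\|_{L^2(K)}\le Ch\|\Psi\|_{H^2(B_K)}$, where $B_K\supset K$ is a ball of radius $Ch$.

*Proof.* Scaling gives $\langle g\rangle\le C\|\nabla g\|_{L^\infty(K)}$ on $K$. Let a subscript $0$ denote the value at a fixed point of $K$. Applying this bound to $(g-g_0)\chi$ proves (I1).

For (I2), expand $D^{k+1}(f\circ x)$ by the chain rule. We have $D^{k+1}x=0$, and for $k\ge2$ each term contains at most one factor $D^kx$.

For (I3), write $b\chi=(b-b_0)(\chi-\chi_0)+\chi_0b+b_0(\chi-\chi_0)$. Use the scaling bound for the first term and (I2) for the second. The third is reproduced by $I$.

For (I4), apply the Bramble–Hilbert lemma in graph coordinates on $B_K$. It gives an affine function $l$ on $\mathbb R^3$ with
$$
\|\Psi-l\|_{L^\infty(B_K)}+\|\nabla(\Psi-l)\|_{L^2(B_K)}+h^2|Dl|\le Ch\|\Psi\|_{H^2(B_K)}.
$$
Use an inverse inequality for $I(\Psi-l)$, and use (I2) for $l|_\Gamma=(l\circ p)\circ x$. ∎

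Let $R:H^1(\Gamma)\to S$ be the Ritz map, defined by $a^*(g-Rg,\chi)=0$ for all $\chi\in S$.

**Lemma 4.** Let $g$ be Lipschitz and $r=g-Rg$.

- **(R1)** $\|r\|\le Ch\inf_{\chi\in S}\|g-\chi\|_{H^1}$.
- **(R2)** $\|r\|_{1,\infty}\le C\|g-Ig\|_{1,\infty}$.
- **(R3)** $\|r-r_B\|_{L^2(B)}\le Chs\|r\|_{1,\infty}$ for each geodesic ball $B$ of radius $s\ge h$, where $r_B$ is the mean over $B$.

Bound (R2) is of Rannacher–Scott type [14]; see [15] for surfaces. We include their weighted-norm argument because our meshes are not the standard ones.

*Proof.* (R1) is the Aubin–Nitsche argument with (I4).

Let $f$ have mean zero, support in $B(q,s)$ and $\|f\|=1$, where $h\le s\le\operatorname{diam}\Gamma$. Put $\Psi=\Lambda^{-1}f$ and $\sigma=s+\operatorname{dist}(\cdot,q)$. Then $\|\Psi\|_{H^2}\le C$.

The Green function of $\Lambda$ satisfies the standard bounds $|\nabla_x^i\nabla_yG(x,y)|\le C\operatorname{dist}(x,y)^{-1-i}$ for $i\le2$. Since $f$ has mean zero, $|\Psi|_2\le Cs^2\sigma^{-3}$ outside $B(q,2s)$. Using $\|\sigma^{-3/2}\|\le Cs^{-1/2}$ and (I4), we obtain
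$$
J_1:=\|\sigma^{3/2}\langle\Psi\rangle\|\le Ch\|\sigma^{3/2}|\Psi|_2\|\le Chs^{3/2}.\tag{8}
$$
Thus $m(r,f)=a^*(r,\Psi-I\Psi)\le Chs\|r\|_{1,\infty}$, which proves (R3).

For (R2), let $e=\Psi-R\Psi$, $J=\|\sigma^{3/2}|e|_1\|$ and $J_0=\|\sigma^{1/2}e\|$. Galerkin orthogonality gives
$$
a^*(e,\sigma^3e)=a^*\big(e,\ \sigma^3(\Psi-I\Psi)+(1-I)(\sigma^3Ie)\big).
$$
By (I1), this yields $J\le C(J_0+J_1)$.

Next let $\Phi=\Lambda^{-1}(\sigma e)$. Hölder's inequality, $W^{2,6}$ regularity and the embedding $W^{1,3/2}\subset L^6$ give
$$
\|\sigma^{-3/2}|\Phi|_2\|\le C\|\sigma^{-3/2}\|_{L^3}\|\sigma e\|_{W^{1,3/2}}\le Cs^{-5/6}\|\sigma^{-1/2}\|_{L^6}(J+J_0)\le Cs^{-1}(J+J_0).
$$
Therefore
$$
J_0^2=a^*(e,\Phi-I\Phi)\le C(h/s)(J_0+J_1)^2.
$$
Take $s$ to be a large fixed multiple of $h$. Then $J\le CJ_1$, and (8) gives $\|e\|_{W^{1,1}}\le Ch^2$. Hence
$$
m(Rg,f)=m(g,f)-a^*(g,e)\le Ch^2\|g\|_{1,\infty}.
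$$
Choose $f$ proportional to $(Rg-(Rg)_K)1_K$. An inverse inequality gives $\|\nabla Rg\|_{L^\infty(K)}\le C\|g\|_{1,\infty}$. Together with $\|Rg\|\le\|g\|_{H^1}$, this shows that $R$ is stable in $W^{1,\infty}$. Apply this to $g-Ig$. ∎

**Geometric perturbation.** Let $m_h$ and $a_h$ be the mass and stiffness forms of $\Gamma_h^n$, and put $\|f\|_h^2=m_h(f,f)$. The metric of $x$ is $(\mathrm{Id}+\rho\nabla\nu)^2+\nabla\rho\otimes\nabla\rho$. For small $\|\rho\|_{1,\infty}$ it follows that $m_h(f,g)=\int_\Gamma\mu fg$ and $a_h(f,g)=\int_\Gamma A\nabla f\cdot\nabla g$, where
$$
\mu=1+\rho\mu_1+O(|\rho|_1^2),\qquad A=\mathrm{Id}+\rho A_1+O(|\rho|_1^2),\tag{9}
$$
with smooth $\mu_1,A_1$. As in [11, 12], the essential point is that no term is linear in $\nabla\rho$.

**Localization.** Put $\ell=(h^2+\tau)^{1/2}\le1$. For $q\in\Gamma$ define
$$
\omega_q=e^{-\alpha\operatorname{dist}(\cdot,q)/\ell},\qquad\|f\|_*=\sup_q\|\omega_qf\|,
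$$
where $\alpha\in(0,1]$ is fixed in the next lemma. A covering by balls of radius $\ell$ and the inverse inequalities give
$$
c\ell\|f\|\le\|f\|_*\le\min\{\|f\|,\,C\ell\|f\|_\infty\},\qquad\|\nabla^i\chi\|_\infty\le Ch^{-1}\|\nabla^i\chi\|_*\tag{10}
$$
for $\chi\in S$ and $i=0,1$.

**Lemma 5.** Let $\|\rho\|_{1,\infty}$ be small, let $\tilde a\in\{a,a_h\}$, and let $\omega=\omega_q$ or $\omega=1$. Suppose that $\chi\in S^3$ satisfies
$$
|m_h(\chi,\phi)+\tau\tilde a(\chi,\phi)|\le\Xi\,\big(\|\omega^{-1}\nabla\phi\|+\ell^{-1}\|\omega^{-1}\phi\|\big)\qquad(\phi\in S^3).
$$
Then $\ell\|\omega\chi\|+\ell^2\|\omega\nabla\chi\|\le C\,\Xi$.

*Proof.* Take $\phi=I(\omega^2\chi)$. By (I1) and $|\nabla\omega|\le\alpha\omega/\ell$, the left side is at least
$$
(c-C\alpha)\big(\|\omega\chi\|^2+\tau\|\omega\nabla\chi\|^2\big).
$$
Fix $\alpha$ small. An inverse inequality allows us to replace $\tau$ by $\ell^2$ in this lower bound. The right side is at most $C\,\Xi\,(\|\omega\nabla\chi\|+\ell^{-1}\|\omega\chi\|)$. ∎

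## 4. The induction hypothesis

Define
$$
\delta=h^k(h+\tau),\qquad\epsilon=\frac{\delta}{h\ell}.
$$
Since $\ell^2\le h+\tau\le2\ell$,
$$
\ell^2h^k\le\delta\le2\ell h^k,\qquad\epsilon\le2h^{k-1}.\tag{11}
$$
For $k=1$ we also have $\epsilon\le h/\sqrt\tau+\sqrt\tau$. So the hypotheses of Theorem 1 make $\epsilon+\ell$ as small as we wish. This is their only use.

At a regular level, split the height function as
$$
\rho=\theta+r,\qquad\theta=R\rho.
$$
By (I2), (R1) and (R2),
$$
\|r\|+h\|r\|_{1,\infty}\le C\kappa h^{k+1}.\tag{12}
$$
We measure $\theta$ by the quantities
$$
Z=\|\theta\|_{H^1},\qquad F=\kappa\delta+\big\||\theta|_1\big\|_*+\frac h\ell Z,\qquad\beta=\frac{F}{h\ell},\qquad\gamma=\beta+\beta^2,
$$
$$
Y_n=\delta^2+\max_{j\le n}\|\theta^j\|^2+\tau\sum_{j=1}^nZ_j^2.
$$

For large $L$ and small $h$, level $0$ is regular and $\kappa_0\le C$, by the interpolation estimates for $I\pi$. Since $I\rho^0=0$, (I2) and (12) give $\|\theta^0\|+h\|\theta^0\|_{1,\infty}\le Ch^{k+1}$. Hence
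$$
Y_0\le C\delta^2,\qquad Z_0\le Ch^k,\qquad\ell F_0\le C\delta.\tag{13}
$$

The induction hypothesis is:

> **(H$_n$)** Levels $0,\dots,n$ are regular, $\max_{j\le n}\kappa_j\le N$, and $Y_n\le N^2\delta^2$.

**Constants $C$ never depend on $N$.** We fix $L$ first, then $N$, and finally take $N^2(\epsilon+\ell)$ sufficiently small. Since (H$_n$) implies (H$_j$) for $j\le n$, each estimate below also holds at earlier levels.

Assume (H$_n$). For $j\ge1$, an inverse inequality and the definition of $Y_j$ give $\ell^2Z_j^2\le CY_j$. Also $F_j\le C(\kappa_j\delta+Z_j)$. With (13), this gives
$$
\ell^2F_n^2+\tau\sum_{j\le n}F_j^2\le C\Big(Y_n+\ell^2\kappa_n^2\delta^2+\tau\sum_{j\le n}\kappa_j^2\delta^2\Big)\le CN^2\delta^2.\tag{14}
$$
Consequently
$$
\ell^2\beta_n^2+\tau\sum_{j\le n}\beta_j^2\le CN^2\epsilon^2,\qquad\tau\sum_{j\le n}\gamma_j\le C\Big(\tau\sum_{j\le n}\beta_j^2\Big)^{1/2}\le CN\epsilon.\tag{15}
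$$
In particular $\ell\beta$ is small, although $\beta$ need not be.

We have $\|\theta\|_\infty\le CN\delta/h=CN\epsilon\ell$, and $Z_n\le CN\epsilon h$ for $n\ge1$. Together with (10), (12) and (13), this gives
$$
\begin{gathered}
\|\theta\|_{1,\infty}+\|\rho\|_{1,\infty}\le C\ell\beta,\qquad\|\rho\|_\infty\le C\ell,\qquad Z+\|\rho\|_{H^1}\le Ch,\\
|\rho|_1^2\le C(\kappa\delta+\ell\beta|\theta|_1).
\end{gathered}\tag{16}
$$
Thus $\Gamma_h^n$ is a small Lipschitz graph over $\Gamma$, and (1) has a unique solution.

## 5. One time step

Assume (H$_n$) and $t_{n+1}\le T$. Primes denote level $n+1$, and all functions are regarded as functions on $\Gamma=\Gamma^n$. We write $\nu'=\nu^{n+1}\circ u$ and $P'=\mathrm{Id}-\nu'\nu'^{\mathsf T}$. The field $(\nu'-\nu)/\tau$ is smooth. Set
$$
V=\frac{x'-x}\tau,\qquad W=V-v,\qquad W_h=V-Iv,\qquad E=x'-u=\rho\nu+\tau W.
$$
Subtracting $m(v,\phi)+a(u,\phi)=0$ from (1) gives
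$$
m_h(W,\phi)+a_h(E,\phi)=\mathcal E(\phi):=(m-m_h)(v,\phi)+(a-a_h)(u,\phi)\qquad(\phi\in S^3).\tag{17}
$$

Let $\mathcal B(g,\psi)$ denote any form $\int_\Gamma g\cdot(B_0\psi+B_1\nabla\psi)$ with smooth tensors $B_0,B_1$. By (9),
$$
\mathcal E(\phi)=\mathcal B(\rho,\phi)+\int_\Gamma O(|\rho|_1^2|\phi|_1).
$$
For a smooth matrix field $Q$, integration by parts gives
$$
a(Qg,\psi)-a(g,Q^{\mathsf T}\psi)=\mathcal B(g,\psi).\tag{18}
$$

### 5.1 The full velocity error

By (17),
$$
m_h(W_h,\phi)+\tau a_h(W_h,\phi)=\mathcal E(\phi)-a_h(\rho\nu,\phi)+(m_h+\tau a_h)(v-Iv,\phi).
$$
By (9) and (18), $a_h(\rho\nu,\phi)$ differs from $a(\rho,\nu\cdot\phi)$ by terms of the same type as $\mathcal E$. The orthogonality of $r$ gives
$$
a(\rho,\nu\cdot\phi)=a(\theta,\nu\cdot\phi)+a\big(r,(1-I)(\nu\cdot\phi)\big)-m\big(r,I(\nu\cdot\phi)\big).
$$
By (I2), (I3), (12) and (16), Lemma 5 therefore applies with $\Xi=C\|\omega(|\theta|_1+|r|+\kappa\delta)\|$. Using both kinds of weight, and then (10), we obtain
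$$
\begin{aligned}
\ell\|W\|_*+\ell^2\|\nabla W\|_*&\le CF,\\
\ell\|W\|+\ell^2\|\nabla W\|&\le C(Z+\kappa\delta),\\
\|W\|_\infty+\ell\|\nabla W\|_\infty&\le C\beta.
\end{aligned}\tag{19}
$$
These bounds hold first for $W_h$, and then for $W$ by (I2) and (11). With (16), they imply
$$
\|E\|_{1,\infty}\le C\ell\beta,\qquad\|E\|_\infty\le C\ell,\qquad\|E\|_{H^1}\le Ch.\tag{20}
$$

Let $g=QW+\rho b$ with smooth $Q$ and $b$. Write $QW=QW_h+Q(Iv-v)$, and note that the last term vanishes at the nodes. By (I2) and (I3),
$$
\|\langle g\rangle\|_{L^q(K)}\le C\big\|h|W_h|_1+\kappa h^k\big\|_{L^q(K)}\qquad(q=2,\infty).
$$
Hence (19) gives
$$
\|\langle g\rangle\|_*\le CF/\ell,\qquad\|\langle g\rangle\|\le C(F/\ell+\kappa h^k),\qquad\|\langle g\rangle\|_\infty\le C\beta.\tag{21}
$$

### 5.2 Equations for the components

Let $Q=P'$ or $Q=\nu'^{\mathsf T}$, and let $\psi\in S^3$ or $\psi\in S$, respectively. Test (17) with $\phi=I(Q^{\mathsf T}\psi)=Q^{\mathsf T}\psi-\zeta$. By (18),
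$$
m_h(QW,\psi)+a(QE,\psi)=\mathcal E(\phi)+(a-a_h)(E,\phi)+m_h(W,\zeta)+a(E,\zeta)+\mathcal B(E,\psi).
$$
Insert $E=\rho\nu+\tau W$, and use (9) and (I3). The right side consists of a form $\mathcal B(\rho,\psi)$ and terms that pair $|\psi|_1$ elementwise with
$$
|\rho|_1^2+|\rho||\nabla E|+h|\rho|_1+(h^2+\tau)|W|+h\tau|\nabla W|.
$$
By (12), (16) and (20), we conclude that
$$
m_h(QW,\psi)+a(QE,\psi)=\mathcal B(\rho,\psi)+\mathcal R(\psi),\qquad|\mathcal R(\psi)|\le C\sum_K\|f\|_{L^2(K)}\|\psi\|_{H^1(K)},\tag{22}
$$
where
$$
f=\kappa\delta+\ell(1+\beta)|\theta|_1+\ell\beta|r|+\ell^2|W|+\ell^3|\nabla W|.
$$
By (10), (12) and (19),
$$
\|f\|_*\le C\ell(1+\beta)F=Ch\ell^2\gamma,\qquad\|f\|\le C\big(\kappa\delta+\ell(1+\beta)Z\big).\tag{23}
$$

### 5.3 The tangential drift

Put $w=P'E/\tau=P'W+\rho b$, where $b=P'\nu/\tau$ is smooth. Let $w_h=Iw$. By (22),
$$
(m_h+\tau a)(w_h,\psi)=\mathcal B(\rho,\psi)+\mathcal R(\psi)+m_h(\rho b,\psi)-(m_h+\tau a)(w-w_h,\psi).
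$$
We apply Lemma 5 with $\omega=\omega_q$. The term $\mathcal R$ contributes $Ch\ell^2\gamma$ to $\Xi$. The last two terms contribute $C\ell F$, by $\|\rho\|_*\le CF$ and (21).

For $\mathcal B(\rho,\psi)$, let $\bar r$ be the mean of $r$ over $B(q,\ell)$. By (R3), the means over consecutive balls $B(q,2^i\ell)$ differ by at most $Ch\|r\|_{1,\infty}$. Summing over these balls against the exponential weight gives
$$
\|\omega(r-\bar r)\|\le C\ell h\|r\|_{1,\infty}\le C\ell F.
$$
Also $\|\omega\bar r\|\le C\ell|\bar r|\le C\|r\|\le CF$. Write $\rho=(r-\bar r)+(\bar r+\theta)$, and integrate by parts in the contribution of the second summand. This yields
$$
|\mathcal B(\rho,\psi)|\le C\ell F\,\big\|\omega^{-1}|\psi|_1\big\|+CF\,\|\omega^{-1}\psi\|.
$$

Since $\ell F=h\ell^2\beta$, Lemma 5 gives $\|w_h\|_*+\ell\|\nabla w_h\|_*\le Ch\ell\gamma$. By (10),
$$
\|w_h\|+\ell\|\nabla w_h\|\le Ch\gamma,\qquad\|w_h\|_\infty+\ell\|\nabla w_h\|_\infty\le C\ell\gamma.\tag{24}
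$$
By (21) and $\kappa h^k\le\min(h,F/\ell^2)$, the same bounds hold for $w$, and $\|w-w_h\|_{H^1}\le Ch(1+\gamma)$.

### 5.4 Projection onto the new surface

By (20), $x'$ lies in the tube around $\Gamma^{n+1}$. Put $z=\nu'\cdot E$. Formula (5) gives
$$
y'=u+\tau\tilde w,\qquad\tilde w=w+\Phi_1[E,w],\qquad\rho'=z+\xi,\qquad\xi=\tau^2\Phi_2[w,w].\tag{25}
$$
By (20), $|\tilde w-w|_1\le C(|w|+\ell|\nabla w|)$. Therefore
$$
\begin{gathered}
\|\tilde w\|_\infty+\ell\|\nabla\tilde w\|_\infty\le C\ell\gamma,\qquad\|\tilde w-w_h\|_{H^1}\le Ch(1+\gamma),\\
\tau\|\tilde w\|_{H^1}\le C\|E\|_{H^1}\le Ch,\qquad\|x'-y'\|_{1,\infty}\le C\ell\beta.
\end{gathered}\tag{26}
$$
Since $\tau\gamma^2\le C\beta^2$, we also have
$$
\|\xi\|+\ell\|\nabla\xi\|\le C\tau^2h\ell\gamma^2\le C\tau h\ell\beta^2.\tag{27}
$$

Finally, the metrics induced by $x'$ and $x$ differ by
$$
\tau(\partial_ix\cdot\partial_jV+\partial_jx\cdot\partial_iV)+\tau^2\partial_iV\cdot\partial_jV.
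$$
We have $P'\partial_jW=\partial_j(w-\rho b)-(\partial_jP')W=O(\gamma)$. We also have $\nu'\cdot\partial_ix=O(\tau+\ell\beta)$ and $|\nabla W|\le C\beta/\ell$. So the metrics differ by $O(\tau(1+\gamma))$, and
$$
m_h'(g,g)\le\big(1+C\tau(1+\gamma)\big)\,m_h(g,g).\tag{28}
$$

## 6. The mesh stays regular

**Lemma 6.** The number $L$ can be fixed, independently of $N$, so that (H$_n$) implies that level $n+1$ is regular and
$$
\max_{j\le n+1}\kappa_j^2\delta^2+\tau\sum_{j\le n}F_j^2\le CY_n.\tag{29}
$$

*Proof.* Let $C_0$ denote constants independent of $L$ and $N$.

By (25) and (26), the map $y^{j+1}\circ(y^j)^{-1}-\mathrm{id}$ has Lipschitz constant at most $\tau(C_0+C\gamma_j)$ on $\Gamma^j$, with respect to Euclidean distance. These constants are small, and (15) bounds their sum by $C_0T+1$. So $y^{n+1}$ is bi-Lipschitz with a constant $C_0$. It is onto by invariance of domain.

Put $\hat x^j=Iy^j$, and extend $v^j$ smoothly to $\mathbb R^3$. Then
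$$
\hat x^{j+1}=\hat x^j+\tau I(v^j\circ\hat x^j)+\tau I\tilde w^j,\qquad\hat x^0=x^0.
$$
For $1\le i\le k$, stability of interpolation, the chain rule and inverse inequalities give
$$
\|D^i\hat x^{j+1}\|_\infty\le(1+C_0\tau)\|D^i\hat x^j\|_\infty+\tau\mathcal P_i+C\tau h^{1-i}\gamma_j.
$$
Here $\mathcal P_i$ is a polynomial in the norms of the lower derivatives of $\hat x^j$, with coefficients $C_0$. By (26), also
$$
\|D^i(x^{n+1}-\hat x^{n+1})\|_\infty\le Ch^{1-i}\ell\beta_n.
$$

For $i\le\max(1,k-1)$, (11) and (15) give
$$
Ch^{1-i}\Big(\ell\beta_n+\tau\sum_{j\le n}\gamma_j\Big)\le CN(\epsilon+h)\le1.
$$
Gronwall's inequality and induction on $i$ bound these derivatives of $\hat x^{n+1}$ and $x^{n+1}$ by a constant $C_0$. Fix $L$ larger than the constants $C_0$ obtained so far.

For $k\ge2$, the case $i=k$ gives
$$
\kappa_{n+1}\le C+Ch^{1-k}\Big(\ell\beta_n+\tau\sum_{j\le n}\gamma_j\Big).
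$$
Since $h^{1-k}\delta\beta_j\le2F_j$, (15) and (14) imply
$$
\kappa_{n+1}^2\delta^2\le C\Big(Y_n+\ell^2\kappa_n^2\delta^2+\tau\sum_{j\le n}\kappa_j^2\delta^2\Big).
$$
Take the maximum over levels, absorb the term containing $\ell^2$, and apply Gronwall's inequality. This bounds the first term of (29), and that bound is trivial for $k=1$. Then (14) bounds the second term. Finally, $\kappa_{n+1}h^{k-1}\le CNh\le1$ when $k\ge2$. ∎

In particular, the splitting $\rho'=\theta'+r'$ is defined, and (12) holds at level $n+1$. Norms at the two levels are uniformly equivalent.

## 7. The change of the Ritz map

The remainder $r'$ is orthogonal to $S$ for the new form $a'^*$. Its image under the *old* Ritz map $R$ plays the role of $\tau$ times a material derivative.

**Lemma 7.** $\ \|Rr'\|_{H^1}\le C\kappa'\delta$ and $\|Rr'\|\le C\tau(1+\gamma)\kappa'\delta$.

*Proof.* Write $y'=\mathrm{id}+\tau\tilde v$, where $\tilde v=v+\tilde w$. By (26),
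$$
\|\nabla\tilde v\|_\infty\le C(1+\gamma),\qquad\tau\|\nabla\tilde v\|\le C(h+\tau).\tag{30}
$$
Let $\mathcal D=a^*-a'^*$. Expanding the metric of $y'$ gives
$$
\mathcal D(f,g)=-\tau\,\mathfrak b(\tilde v;f,g)+\int_\Gamma O\big(\tau^2|\nabla\tilde v|^2|f|_1|g|_1\big),\tag{31}
$$
where
$$
\mathfrak b(U;f,g)=\int_\Gamma(\operatorname{div}U)(\nabla f\cdot\nabla g+fg)-(\nabla U+\nabla U^{\mathsf T})\nabla f\cdot\nabla g
$$
is the transport form of [11, 12]. In particular,
$$
|\mathcal D(r',g)|\le C\tau\|\nabla\tilde v\|\,\kappa'h^k\|g\|_{H^1}.\tag{32}
$$

The function $\chi=Rr'$ satisfies $a^*(\chi,\phi)=\mathcal D(r',\phi)$ for $\phi\in S$. Hence $\|\chi\|_{H^1}\le C\tau\|\nabla\tilde v\|\kappa'h^k$. With (30), this proves the first bound.

For the second bound, let $\Psi=\Lambda^{-1}\chi$, so that $\|\Psi\|_{H^2}\le C\|\chi\|$. Then
$$
\|\chi\|^2=a^*(\chi,\Psi-I\Psi)-\mathcal D(r',\Psi-I\Psi)+\mathcal D(r',\Psi).
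$$
By (I4), (30) and (32), the first two terms are at most $C\tau(1+\gamma)\kappa'\delta\|\chi\|$. So is the remainder in (31) for the third term, by both bounds in (30). It remains to prove
$$
|\mathfrak b(\tilde v;r',\Psi)|\le C(1+\gamma)\kappa'\delta\,\|\Psi\|_{H^2}.\tag{33}
$$

Let $U=w_h-(w_h\cdot\nu)\nu$, and decompose
$$
\tilde v=v+(\tilde w-w_h)+(w_h\cdot\nu)\nu+U.
$$
The first three parts satisfy (33) by (12), (24) and (26):

- For the smooth field $v$, integration by parts gives the bound $C\|r'\|\|\Psi\|_{H^2}$.
- The second part contributes at most $C\|\tilde w-w_h\|_{H^1}\|r'\|_{1,\infty}\|\Psi\|_{H^1}$.
- The normal part contributes at most $C\|w_h\|\|r'\|_{1,\infty}\|\Psi\|_{H^1}$, because derivatives of $w_h\cdot\nu$ do not enter $\mathfrak b$.

For the tangential field $U$ we use the identity
$$
\mathfrak b(U;r',\Psi)=-m(U\cdot\nabla r',\Lambda\Psi)-a^*(r',U\cdot\nabla\Psi).\tag{34}
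$$
For smooth data, it follows by differentiating the invariance of $a^*$ under simultaneous pullback of the metric and both arguments by the flow of $U$. It extends by approximation to Lipschitz $U$ and $r'$, and to $\Psi\in H^2$. The first term on the right is at most $C\|w_h\|\|r'\|_{1,\infty}\|\Psi\|_{H^2}$, as required.

For the second term, put $g=U\cdot\nabla\Psi=w_h\cdot\nabla\Psi$. Write $w_h=\sum_iw_i\phi_i$ in the nodal basis. Let $c_i\in\mathbb R^3$ be the mean of $\nabla\Psi$ over $\operatorname{supp}\phi_i$, and put $g_h=\sum_i(w_i\cdot c_i)\phi_i\in S$. Then
$$
g-g_h=\sum_i\phi_i\,w_i\cdot(\nabla\Psi-c_i).
$$
Poincaré's inequality on the patches gives
$$
\|g-g_h\|_{W^{1,1}}\le C\|w_h\|\|\Psi\|_{H^2},\qquad\|g_h\|_{H^1}\le C\|w_h\|_{1,\infty}\|\Psi\|_{H^2}.
$$
Since $a^*(r',g_h)=\mathcal D(r',g_h)$, the bounds (24), (30) and (32) yield
$$
|a^*(r',g)|\le C\kappa'h^k\big(h\gamma+(h+\tau)\gamma\big)\|\Psi\|_{H^2}.
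$$
This proves (33). ∎

## 8. Proof of Theorem 1

### The energy estimate

We have $z-\rho=\tau(\nu'\cdot W+b_0\rho)$, where $b_0=(\nu\cdot\nu'-1)/\tau$ is smooth. By (R1) and (21),
$$
\|(1-R)(z-\rho)\|\le C\tau F.
$$
Put $\tilde\theta=Rz$. Equation (22) with $Q=\nu'^{\mathsf T}$ becomes
$$
\begin{aligned}
m_h(\tilde\theta-\theta,\psi)+\tau a^*(\tilde\theta,\psi)={}&\tau\big[\mathcal B(\rho,\psi)+\mathcal R(\psi)+m_h(b_0\rho,\psi)+m(z,\psi)\big]\\
&-m_h\big((1-R)(z-\rho),\psi\big).
\end{aligned}
$$
Take $\psi=\tilde\theta$. Since $\|z\|\le\|\rho\|+\|f\|$, the right side is at most
$$
C\tau(\|\rho\|+\|f\|)\|\tilde\theta\|_{H^1}+C\tau F\|\tilde\theta\|.
$$
Let $\varsigma\in(0,1)$, to be fixed below independently of $N$. For small $\tau$, Young's inequality, (12) and (23) give
$$
\|\tilde\theta\|_h^2+\tau\|\tilde\theta\|_{H^1}^2\le(1+C_\varsigma\tau)\|\theta\|_h^2+C\tau\big(\kappa^2\delta^2+\ell^2(1+\beta)^2Z^2+\varsigma F^2\big).\tag{35}
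$$

Applying $R$ to $\theta'=z+\xi-r'$ gives $\theta'=\tilde\theta+R\xi-Rr'$. Put
$$
\lambda_n=\tau(1+\beta_n^2/\epsilon).
$$
By (15), $\lambda_n\le1$ and $\sum_{j\le n}\lambda_j\le T+1$. Moreover, $\tau(1+\gamma)\le2\lambda$ and $\tau h\ell\beta^2\le\lambda\delta$. Thus (27), (R1) and Lemma 7 give
$$
\|\theta'-\tilde\theta\|\le C\lambda\kappa'\delta,\qquad\|\theta'-\tilde\theta\|_{H^1}\le C(\kappa'\delta+\ell\beta F).
$$
By (15), we may assume that $\ell^2(1+\beta)^2\le\varsigma$. Combining these bounds with (35), (28) and (29), we obtain
$$
\|\theta^{n+1}\|_h^2+c\tau Z_{n+1}^2\le\|\theta^n\|_h^2+C_\varsigma\lambda_nY_n+C\varsigma\tau F_n^2+C\tau\ell^2(1+\beta_n)^2Z_n^2.\tag{36}
$$
Here each norm $\|\cdot\|_h$ is taken at its own level.

For $n\ge1$, the last term is at most $C\varsigma\tau Z_n^2$. For $n=0$, (13) and (11) bound it by $C\ell^2(\ell^2+\epsilon^2)h^{2k}\le C\delta^2$. Summing (36) and using (29) gives
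$$
Y_{n+1}\le C\delta^2+C\varsigma Y_n+C_\varsigma\sum_{j\le n}\lambda_jY_j.
$$
Fix $\varsigma$ with $C\varsigma\le\frac12$, and absorb the second term using $Y_n\le Y_{n+1}$. Gronwall's inequality and (29) yield
$$
Y_{n+1}\le C_1^2\delta^2,\qquad\kappa_{n+1}\le C_1,
$$
with $C_1$ independent of $N$. Choose $N\ge C_1$ large enough for (H$_0$), and then choose $c_0$ small. By induction, (H$_n$) holds whenever $t_n\le T$.

### The error bounds

Now $N$ is a fixed constant. Since $x^n$ is uniformly Lipschitz and $p^n\circ x^n$ is uniformly bi-Lipschitz, $x^n$ is a uniformly bi-Lipschitz embedding. From (H$_n$), (11)–(13) and inverse inequalities,
$$
\|\rho^n\|\le C\delta,\qquad\|\rho^n\|_{H^1}\le Ch^k,\qquad\|\rho^n\|_\infty\le C\delta/h\le C(\tau+h^k).
$$
By Proposition 2,
$$
|d(x^n,t_n)|\le|\rho^n|+C\tau,\qquad|\nu_h^n-\nabla d(x^n,t_n)|\le C(|\rho^n|_1+\tau).
$$
This proves (2) and (3).

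Let $\mathcal V$ be a smooth extension of the exact velocity to $\mathbb R^3\times[0,T]$. By Proposition 2, (25) and (26),
$$
y^{n+1}=y^n+\tau\mathcal V(y^n,t_n)+O(\tau^2+\tau\ell\gamma_n)
$$
uniformly on $M$. This is a perturbed Euler method for the exact trajectories. By (15), the perturbations sum to at most $C(\tau+\ell\epsilon)=C(\tau+\delta/h)$. Since $|y^0-\pi|\le Ch^{k+1}$ and $|x^n-y^n|=|\rho^n|$, Gronwall's inequality proves (4).

### The time-continuous scheme

Let $k\ge2$ and fix $h\le c_0$. With the mass and stiffness matrices $\mathbf M$ and $\mathbf A$, scheme (1) reads
$$
\big(\mathbf M(x^n)+\tau\mathbf A(x^n)\big)(x^{n+1}-x^n)=-\tau\mathbf A(x^n)x^n.
$$
For all small $\tau$, the iterates lie in one compact set of nondegenerate nodal vectors. As $\tau\to0$, they therefore converge on $[0,T]$ to the solution of $\mathbf M(x)\dot x+\mathbf A(x)x=0$. The bounds (2)–(4) pass to the limit. ∎
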